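\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\mathrm{Re}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
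\title{Multiplicative relations of arbitrary length\\ between singular moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theorem of Pila and Tsimerman, and its explicit versions due to Riffaut and to Bilu, Gun and Tron, concern multiplicative relations between a fixed number of singular moduli. We study relations of all lengths at once. We show that there is an absolute constant~$M$ such that, in any product of powers of singular moduli equal to a rational number times a unit, the exponents are invariant under the $M$-th power of every Galois automorphism. The only exceptions are the factors with complex multiplication by $\Q(\sqrt{-3})$, for which the statement is false whatever~$M$ may be. The proof uses a sieve to find primes that distinguish between singular moduli of different conductors.
\end{abstract}

{\footnotesize\tableofcontents}

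\section{Introduction}

The values of the $j$-function at imaginary quadratic points are called \textit{singular moduli}. They are algebraic integers. Each of them belongs to an imaginary quadratic order, of discriminant~$\Delta$ say, and ${K=\Q(\sqrt\Delta)}$ is called its \textit{CM field}. If~$x$ has discriminant~$\Delta$, then $\Gal(K(x)/K)$ is the class group $\Cl(\Delta)$, and this group permutes the singular moduli of discriminant~$\Delta$ simply transitively; see \cite[\S11]{Co13}.

Pila and Tsimerman~\cite{PT17} showed that, for given~$k$, only finitely many $k$-tuples of distinct non-zero singular moduli are multiplicatively dependent and minimal with this property. The products $x_1^{m_1}\cdots x_k^{m_k}$ lying in~$\Q^\times$ were listed by Riffaut~\cite{Ri19} for ${k=2}$. For ${k=3}$, Fowler~\cite{Fo20} treated the exponents equal to~$1$, and Bilu, Gun and Tron~\cite{BGT} bounded the discriminants by $10^{10}$ for arbitrary exponents. Both sources of ineffectivity in the method of~\cite{PT17}, point counting and Siegel zeros, have since been removed \cite{Bi24,OAI}, and an effective Zilber--Pink theorem has been announced~\cite{OAIZP}. In another direction, singular moduli are never units \cite{Ha15,BHK20,Li21}, and only finitely many are $S$-units for a given finite set~$S$ of primes~\cite{HMR24}.

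In all these results the number of factors is fixed. No bound for the discriminants can be independent of~$k$, because the norm of every singular modulus is rational. The question that remains is whether all relations come from taking norms. We show that they do, outside one CM field.

\begin{theorem}
\label{thmain}
There is a positive integer~$M$ with the following property. Let ${x_1,\ldots,x_k}$ be any number of distinct non-zero singular moduli and ${m_1,\ldots,m_k}$ non-zero integers. Assume that
$$
x_1^{m_1}\cdots x_k^{m_k}
$$
is a rational number times an algebraic unit. If the CM field of~$x_i$ is not $\Q(\sqrt{-3})$, then, for every ${\sigma\in\Gal(\bar\Q/\Q)}$, the conjugate $x_i^{\sigma^M}$ occurs in the product, with the exponent~$m_i$.
\end{theorem}

Thus, apart from the factors with CM field $\Q(\sqrt{-3})$, the product consists of powers of norms of singular moduli to the fields fixed by the groups $\Cl(\Delta)^M$. The constant~$M$ depends neither on~$k$, nor on the exponents, nor on the discriminants.

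Besides the norms to~$\Q$ there are two further types of relations, which explain the form of the statement. We construct them in Subsection~\ref{ssex}.

\begin{description}
\item[Genus type]
There are relations ${x_1^{m_1}\cdots x_k^{m_k}=1}$ in which all the discriminants are fundamental and as large as we please, and the exponents change sign from one genus to another. Hence~$M$ must be even, and discarding finitely many discriminants does not change this.

\item[Eisenstein type]
For every~$M$ there is a relation ${x_1^{m_1}\cdots x_k^{m_k}=1}$ between singular moduli with CM field $\Q(\sqrt{-3})$ whose exponents are not invariant under all~$\sigma^M$. Hence this field must be excluded.
\end{description}

We expect that ${M=2}$ works for all but finitely many of the discriminants in question. We do not prove this: our method says nothing about class group characters of small even order.

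Theorem~\ref{thmain} yields a counterpart, for any number of factors, of the description of the field $\Q(x^my^n)$ in \cite[Theorem~1.2]{BGT}.

\begin{corollary}
\label{cprim}
Let ${x_1,\ldots,x_k}$ be distinct singular moduli, none with CM field $\Q(\sqrt{-3})$, and ${m_1,\ldots,m_k}$ non-zero integers. If ${\sigma\in\Gal(\bar\Q/\Q)}$ fixes $x_1^{m_1}\cdots x_k^{m_k}$, then~$\sigma^M$ permutes ${x_1,\ldots,x_k}$, respecting the exponents.
\end{corollary}

Galois theory separates different CM fields. The difficulty is to exclude cancellation between the infinitely many conductors belonging to one field, and this is the content of our second theorem. For ${x\in\bar\Q^\times}$ let $\dv x$ be the function ${\gP\mapsto v_\gP(x)}$ on the finite places of~$\bar\Q$, where ${v_\gP(p)=1}$ for ${\gP\mid p}$.

\begin{theorem}
\label{thind}
There is an absolute constant~$C$ with the following property. Let ${\Delta\le-C}$ be a discriminant with ${\Q(\sqrt\Delta)\ne\Q(\sqrt{-3})}$, and let~$\chi$ be a character of $\Cl(\Delta)$ whose order is odd or at least~$C$. For every ${n\ge1}$ pick a singular modulus~$x_n$ of discriminant $\Delta n^2$. Then the functions
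$$
\sum_{\sigma\in\Cl(\Delta n^2)}\chi(\sigma)\dv x_n^\sigma\qquad(n=1,2,3,\ldots)
$$
are linearly independent over~$\C$. In particular, the norms to~$\Q$ of ${x_1,x_2,x_3,\ldots}$ are multiplicatively independent.
\end{theorem}

By the work of Gross and Zagier~\cite{GZ85}, the primes dividing~$x_n$ come from the integers ${(3|\Delta|n^2-t^2)/4}$. To find a primitive divisor of every~$x_n$ one would need one of these integers to be a prime, up to a bounded factor. This is essentially an open problem of Hardy and Littlewood. We prove something weaker, which suffices: every finite set of indices contains \textit{some} index possessing a prime that the others lack. A larger set requires a larger prime, but it also permits more averaging, and the size required turns out to be just the limit of the half-dimensional sieve. We pass this limit by the switching device of Iwaniec~\cite{Iw72}. The averaging, and the treatment of very dense sets, follow the method of Fouvry and Iwaniec~\cite{FI97}, carried over to indefinite forms of varying discriminant.

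The proof uses one recent result, the zero-free half-plane for Dirichlet $L$-functions~\cite{OAI}, which we state as Theorem~\ref{thqrh}.

\paragraph{Plan of the article}
Section~\ref{sprel} contains the preliminaries. In Section~\ref{sseq} we state our two main tools, which produce large prime divisors for sparse and for dense sets of conductors. They are proved in Sections~\ref{ssparse} and~\ref{sdense}. We deduce Theorem~\ref{thind} in Section~\ref{sind} and Theorem~\ref{thmain} in Section~\ref{smain}.

\subsection{Notation and conventions}

The letters~$p$ and~$\ell$ denote primes, and $\mu,\Lambda,\tau$ are the M\"obius, von Mangoldt and divisor functions. We put ${\ee(y)=\exp(2\pi iy)}$, and ${d\sim U}$ means ${U\le d<2U}$. In a fraction $\bar s/r$ the bar denotes the inverse modulo~$r$.

We write ${\kappa,\kappa_0,\kappa_1,\ldots}$ for small positive absolute constants. An estimate containing~$\eta$ holds for every ${\eta>0}$, with constants depending on~$\eta$. Other implied constants are absolute unless we say otherwise. The parameter~$X$ is always sufficiently large.

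Up to Section~\ref{sind}, we denote by ${D\ne-3}$ a negative fundamental discriminant, and
$$
A=3|D|.
$$
Then ${A\equiv0,1\bmod4}$, no square of a prime ${\ell\ge5}$ divides~$A$, and \textit{$A$ is not a square}. This last property is the reason for excluding $\Q(\sqrt{-3})$.

\section{Prime divisors, quadratic roots, sieves}
\label{sprel}

\subsection{Prime divisors of singular moduli}

We need the following form of the Gross--Zagier factorization.

\begin{proposition}
\label{pgz}
Let ${x\ne0}$ be a singular modulus of discriminant~$\Delta$, and let~$\gP$ lie above a prime ${p\nmid6\Delta}$.
\begin{enumerate}
\item
\label{inec}
If ${v_\gP(x)>0}$, then ${p\mid3|\Delta|-t^2}$ for some ${t\equiv\Delta\bmod2}$ with ${t^2<3|\Delta|}$.

\item
\label{isuf}
Assume that ${p\equiv2\bmod3}$, that ${p>2\sqrt{3|\Delta|}}$, and that
$$
3|\Delta|-t^2=\delta pm,
$$
where either ${\delta=4}$, or ${\delta=16}$ and~$\Delta$ is odd, and where~$m$ is a product of distinct primes ${\ell\equiv1\bmod3}$ not dividing~$\Delta$. Then every character~$\chi$ of $\Cl(\Delta)$ satisfies
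$$
\Bigl|\sum_{\sigma\in\Cl(\Delta)}\chi(\sigma)v_\gP(x^\sigma)\Bigr|=3\prod_{\ell\mid m}|1+\chi(\gl)|,
$$
where~$\gl$ is either ideal of norm~$\ell$ in the order~$\calO$ of discriminant~$\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let~$E_0$ be the curve with $j$-invariant~$0$ over the residue field of~$\gP$. If ${p\equiv1\bmod3}$, then~$E_0$ is ordinary with endomorphism ring $\Z[\zeta_3]$, and ${v_\gP(x)=0}$ by Deuring's reduction theorem. So let ${p\equiv2\bmod3}$. Then the endomorphism ring of~$E_0$ is
$$
\calR=\bigl\{\tfrac1{\sqrt{-3}}(\alpha+\beta J):\ \alpha,\beta\in\Z[\zeta_3],\ \alpha\equiv\beta\bmod\sqrt{-3}\bigr\},
$$
where ${J^2=-p}$ and ${J\alpha=\bar\alpha J}$.

We recall two facts; see \cite[\S\S2, 3]{GZ85} and~\cite{Gr86}, and~\cite{LV15} for non-maximal orders. First, the singular moduli of discriminant~$\Delta$ divisible by~$\gP$ correspond bijectively to the optimal embeddings ${\calO\to\calR}$ which induce reduction modulo~$\gP$ on the tangent space, taken up to conjugation by ${\calR^\times=\Z[\zeta_3]^\times}$. Second, the valuation of such a singular modulus is $3r$, where~$r$ is the largest integer for which the image of~$\calO$ lies in ${\Z[\zeta_3]+p^{r-1}\calR}$.

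An embedding is determined by the image of ${(\Delta+\sqrt\Delta)/2}$. Comparing traces and norms, we find that this image must have
$$
\alpha=\frac{t+\Delta\sqrt{-3}}2,\qquad t\equiv\Delta\bmod2,\qquad t^2+4p\beta\bar\beta=3|\Delta|.
$$
If the embedding is optimal, then ${\beta\ne0}$, because ${\Delta\ne-3}$. This proves item~\ref{inec}.

Now assume the hypotheses of item~\ref{isuf}. The condition on the tangent space prescribes $t\bmod p$ as one of the square roots of $3|\Delta|$. Since ${p>2\sqrt{3|\Delta|}}$, it prescribes~$t$ itself, which is the given integer up to sign. Each ideal of $\Z[\zeta_3]$ of norm $\delta m/4$ has three generators ${\beta\equiv\alpha\bmod\sqrt{-3}}$, and they give one conjugacy class of embeddings~$\iota_\beta$. These embeddings are optimal, because~$\beta$ is prime to~$\Delta$, and they have ${r=1}$, because ${p\nmid\beta}$.

Fix one~$\beta$, and let~$x_0$ be the corresponding singular modulus. All the ideals in question are generated by the numbers ${\beta'=\beta\bar\pi/\pi}$, where $(\pi)$ runs through the divisors of $(\beta)$ prime to~$2$. We have ${\bar\pi\iota_\beta=\iota_{\beta'}\bar\pi}$, so that~$\bar\pi$ is an $\calO$-linear isogeny from $(E_0,\iota_\beta)$ to $(E_0,\iota_{\beta'})$. If~$\pi$ has prime norm~$\ell$, the kernel is $E_0[\gl]$ for an ideal ${\gl\subset\calO}$ of norm~$\ell$. In general the kernel is the sum of these groups over ${\ell\mid\pi\bar\pi}$. Hence the singular moduli divisible by~$\gP$ are the images of~$x_0$ under the divisors of $\prod_{\ell\mid m}\gl$. These images are distinct, and each has valuation~$3$. Item~\ref{isuf} follows.
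\end{proof}

\subsection{Roots of quadratic congruences}

\begin{lemma}
\label{lspace}
For real~$\vartheta$ and ${U\ge1}$ there are $O(A^{1/2+\eta})$ pairs of integers $(d,\nu)$ with
$$
d\sim U,\qquad\nu^2\equiv A\bmod d,\qquad|\nu/d-\vartheta|\le\sqrt A/U.
$$
\end{lemma}

\begin{proof}
Such a pair is determined by the integral form ${Q=d(x+\nu y/d)^2-Ay^2/d}$. We have ${|Q|\le5Q_0}$, where ${Q_0=U(x+\vartheta y)^2+Ay^2/U}$ is positive definite of determinant~$A$. Choose a basis of~$\Z^2$ reduced for~$Q_0$. In this basis ${Q=ax^2+2bxy+a'y^2}$, with ${aa'\ll A}$ and ${b^2-aa'=A}$. Hence ${b\ll\sqrt A}$, and $a,a'$ are complementary divisors of ${b^2-A\ne0}$.
\end{proof}

The next estimate says that two conductors have few large primes in common. Its proof is modelled on the overlap estimate of Duffin and Schaeffer~\cite{DS41}.

\begin{proposition}
\label{pcommon}
Let $f,f'$ be positive integers and ${P\ge1}$. There are $O(A^{1+\eta}ff'/P)$ primes ${p\ge P}$, not dividing~$f$, for which there exist integers $t,t'$ with
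$$
|t|<\sqrt Af,\qquad|t'|<\sqrt Af',\qquad p\mid Af^2-t^2,\qquad p\mid tf'-t'f\ne0.
$$
\end{proposition}

\begin{proof}
It suffices to count the primes ${p\sim U}$ and to sum over ${U=2^jP}$. Write ${t=\nu f-kp}$ and ${t'=\nu f'-k'p}$, choosing~$\nu$ so that ${0\le k<f}$. Then
$$
0<|k'f-kf'|\le2\sqrt Aff'/U,
$$
which leaves at most $4\sqrt Aff'/U$ pairs $(k,k')$. Moreover ${\nu^2\equiv A\bmod p}$ and ${|\nu/p-k/f|\le\sqrt A/U}$, so Lemma~\ref{lspace} applies for each~$k$.
\end{proof}

Let ${B>0}$ be a non-square integer. An integral form ${Q=ax^2+2bxy+a'y^2}$ with ${b^2-aa'=B}$ is called \textit{reduced} if ${a,a'>0}$ and ${2b>a+a'}$. Its coefficients are then at most~$4B$. Zagier's reduction theory \cite[\S\S13, 14]{Za81} gives a bijection between
\begin{itemize}
\item
the pairs $(d,\nu\bmod d)$ with ${d>0}$ and ${\nu^2\equiv B\bmod d}$, and
\item
the triples $(Q,r,s)$ with~$Q$ reduced, ${r\ge1}$, ${s\ge0}$ and ${\gcd(r,s)=1}$.
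\end{itemize}
It is defined by
\begin{equation}
\label{epar}
Q(rx+uy,sx+vy)=dx^2+2\nu xy+\frac{\nu^2-B}dy^2,\qquad rv-su=1.
\end{equation}
In particular,
\begin{equation}
\label{eroot}
d=Q(r,s),\qquad\frac\nu d\equiv-\frac{\bar s}r+\frac{br+a's}{rQ(r,s)}\bmod1.
\end{equation}

Put
$$
W_h(B;q)=\sum_{\substack{\nu\bmod q\\ \nu^2\equiv B\bmod q}}\ee(h\nu/q).
$$
By a \textit{weight} we mean a smooth function~$\omega$ supported in $[1,2]$ with ${\omega,\omega''\ll1}$. Duke, Friedlander and Iwaniec \cite[Theorem~1.1]{DFI12} proved that, for a fundamental discriminant ${B>1}$, positive integers $h,k$ and ${U\ge1}$,
\begin{equation}
\label{edfi}
\sum_{k\mid q}\omega(q/U)W_h(B;q)\ll h^{1/4}(U+h\sqrt B)^{3/4}B^{1/8-1/1331}.
\end{equation}
We need a saving for discriminants with a large square factor as well.

\begin{lemma}
\label{lweyl}
There is ${\kappa_0>0}$ such that, if ${X\le Af^2\le4X}$, ${1\le|h|\le X^{\kappa_0}}$ and ${U\le X^{1/2+\kappa_0}}$, then for every ${k\ge1}$ and every weight~$\omega$
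$$
\sum_{k\mid q}\omega(q/U)W_h(Af^2;q)\ll X^{1/2-\kappa_0}.
$$
\end{lemma}

\begin{proof}
We may assume that ${h>0}$. Write ${Af^2=Bf_0^2}$ with~$B$ fundamental. Let ${g=\gcd(q,f_0^2)}$, and let~$g_0^2$ be the largest square dividing~$g$. The square roots of $Bf_0^2$ modulo~$q$ are the numbers $tg/g_0$ with ${t\equiv\nu f_0g_0/g}$ and ${\nu^2\equiv B}$ modulo $q/g$. Therefore
$$
W_h(Bf_0^2;q)=
\begin{cases}
g_0W_{hf_0/g}(B;q/g),&g_0\mid h,\\
0,&g_0\nmid h.
\end{cases}
$$
We fix~$g$ and detect the condition ${\gcd(q/g,f_0^2/g)=1}$ by M\"obius inversion. This leaves $X^{o(1)}$ sums of the form~\eqref{edfi}, with coefficients at most~$h$ and with parameters ${h'\le hf_0}$, ${U'\le U}$ and~$k'$.

Fix a small ${\gamma>0}$, and let~$\kappa_0$ be much smaller still. If ${B\ge X^\gamma}$, then~\eqref{edfi} bounds each sum by $O(X^{1/2+\kappa_0-\gamma/1331})$, which suffices. If ${k'\ge X^\gamma}$ or ${U'\le X^{1/2-\gamma}}$, the trivial bound ${W_{h'}(B;q)\ll\tau(q)}$ suffices.

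In the remaining case we follow Hooley~\cite{Ho63} and substitute~\eqref{eroot}. There are $X^{O(\gamma)}$ forms, and ${r,s\le X^{1/4+\gamma}}$. The terms with ${r\le X^{1/6}}$ contribute at most $X^{5/12+O(\gamma)}$. Fix a larger~$r$ and the class of~$s$ modulo~$k'$. By Weil's bound and completion, the sum of $\ee(-h'\bar s/r)$ over any interval of these~$s$ is at most ${X^{1/4+O(\gamma)}r^{-1/2}\gcd(h',r)^{1/2}}$. The remaining factor has size and total variation at most $X^{1/4+O(\gamma)}/r$. Summing over ${r>X^{1/6}}$, we again obtain $X^{5/12+O(\gamma)}$.
\end{proof}

\subsection{$L$-functions and sieves}

\begin{theorem}[{\cite[Theorem~1.1]{OAI}}]
\label{thqrh}
No Dirichlet $L$-function vanishes in the half-plane ${\Re s>7/8}$.
\end{theorem}

Put
$$
w_0=\exp\bigl((\log X)^{1/4}\bigr).
$$
Let~$\psi$ be a non-principal character of modulus at most~$X^2$. By the standard arguments of \cite[Chapter~5]{IK04}, Theorem~\ref{thqrh} implies that for ${w_0\le u\le v}$
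\begin{equation}
\label{epnt}
\sum_{u\le\ell<v}\frac{\psi(\ell)}\ell\ll w_0^{-1/10},\qquad\sum_{u\le\ell<v}\frac1\ell=\log\frac{\log v}{\log u}+O(w_0^{-1/10}),
\end{equation}
and that for ${\Re s\ge19/20}$
\begin{equation}
\label{elind}
L(s,\psi)^{\pm1}\ll(X|s|)^\eta,\qquad\Bigl(\frac{s-1}s\zeta(s)\Bigr)^{\pm1}\ll|s|^\eta.
\end{equation}

Let~$\calP$ be a finite set of primes. An \textit{upper} (or \textit{lower}) \textit{sieve for~$\calP$ of level~$R$} is a function ${\theta(n)=\sum_{d\mid n}\lambda_d}$ which majorizes (or minorizes) the indicator of the integers with no prime factor in~$\calP$. Here ${\lambda_1=1}$, ${|\lambda_d|\le1}$, and~$\lambda$ is supported on the square-free ${d\le R}$ composed of primes of~$\calP$. For a multiplicative function~$g$ with ${0\le g(\ell)<1}$ we put
$$
\theta[g]=\sum_d\lambda_dg(d),\qquad V(\calP,g)=\prod_{\ell\in\calP}(1-g(\ell)).
$$
If ${\calP\subset[2,y)}$ and ${s\ge1}$, the fundamental lemma \cite[Lemma~6.3]{IK04} provides an upper and a lower sieve~$\theta^\pm$ of level~$y^s$ such that
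\begin{equation}
\label{efl}
\theta^\pm[g]=\bigl(1+O(\exp(-s))\bigr)V(\calP,g)
\end{equation}
for all~$g$ with ${(1-g(\ell))^{-1}\le1+20/\ell}$. We call these sieves \textit{standard}. Note that always ${\theta^+[g]\ge V(\calP,g)}$.

We will use the half-dimensional sieve so close to its limit that its usual error term is too large. The following version takes advantage of~\eqref{epnt}.

\begin{lemma}
\label{lhalf}
Let ${w_0\le z\le X}$, ${z\le R\le z^2}$ and ${\calP\subset[w_0,z)}$. There is a lower sieve~$\theta$ for~$\calP$ of level~$R$ such that
$$
\theta[g]\ge\frac{\sqrt{\log w_0\,\log(R/z)}}{2\log z}-O(w_0^{-1/20})
$$
for every~$g$ satisfying
\begin{equation}
\label{ehalf}
\sum_{\ell\in\calP,\ u\le\ell<v}g(\ell)=\frac12\log\frac{\log v}{\log u}+O(w_0^{-1/10})\qquad(w_0\le u\le v\le z).
\end{equation}
\end{lemma}

\begin{proof}
Take Rosser's weights: ${\lambda_d=\mu(d)}$ if ${d=\ell_1\cdots\ell_k}$, with ${\ell_1>\cdots>\ell_k}$ in~$\calP$ and ${\ell_1\cdots\ell_{j-1}\ell_j^2<R}$ for all even ${j\le k}$. In the part of $\theta[g]$ with given~$k$, replace the measure $\sum g(\ell)\delta_{\log\ell}$ by $du/2u$ in one variable at a time. When the other variables are fixed, each variable ranges over an interval. The two measures together have mass at most $\log\log X$. So by~\eqref{ehalf} the total error is
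$$
\ll w_0^{-1/10}\sum_{k\ge1}k\frac{(\log\log X)^{k-1}}{(k-1)!}\ll w_0^{-1/20}.
$$
The resulting expression is ${I^-(\log R,\log z)}$, where, with ${y_0=\log w_0}$,
\begin{align*}
I^-(r,y)&=1-\int_{y_0<u<y}I^+(r-u,u)\frac{du}{2u},\\
I^+(r,y)&=1-\int_{y_0<u<\min\{y,r/2\}}I^-(r-u,u)\frac{du}{2u}.
\end{align*}

Let~$F^\pm$ be the functions of the half-dimensional sieve~\cite{Iw76}. They satisfy ${F^-\le1\le F^+}$ and
$$
\bigl(\sqrt sF^\pm(s)\bigr)'=\frac{F^\mp(s-1)}{2\sqrt s},
$$
for ${s>2}$ with the upper sign and for ${s>1}$ with the lower one. Moreover ${F^-(1)=0}$, and $\sqrt sF^+(s)$ is a constant greater than~$1$ on $(0,2]$. Hence the functions $\sqrt{y_0/y}\,F^\pm(r/y)$ satisfy the same two equations as~$I^\pm$, with the initial term~$1$ replaced by $F^\pm(r/y_0)$. Induction on $\lfloor r/y_0\rfloor$ gives
$$
I^-(r,y)\ge\sqrt{y_0/y}\,F^-(r/y),\qquad I^+(r,y)\le\sqrt{y_0/y}\,F^+(r/y).
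$$
It remains to note that ${F^-(s)\ge\frac12\sqrt{s-1}}$ on $[1,2]$.
\end{proof}

\section{The integers $Af^2-t^2$}
\label{sseq}

For a positive integer~$f$ put ${\delta_f=16}$ if ${Af^2\equiv1\bmod8}$, and ${\delta_f=4}$ otherwise. Set
$$
n=n(f,t)=\frac{Af^2-t^2}{\delta_f}.
$$
The number~$n$ is an integer prime to~$6$ exactly when~$t$ lies in a certain non-empty set of classes modulo~$96$, which depends only on~$A$ and $f\bmod96$. We call~$t$ \textit{admissible} for~$f$ if it lies in one of these classes and no prime ${\ell\ge5}$ divides both~$t$ and~$f$. In this case
\begin{equation}
\label{eadm}
3\nmid t,\qquad\gcd(n,6f)=1,\qquad n\equiv2\bmod3.
\end{equation}

Let~$\chi$ be a character of $\Cl(Dc^2)$. A prime ${\ell\nmid Ac}$ is called \textit{bad} if it splits in $\Q(\sqrt D)$ and ${\chi(\gl)=-1}$ for the ideals of norm~$\ell$. Let~$f$ be a multiple of~$c$. A prime ${p\equiv2\bmod3}$ is called \textit{good for~$f$} if ${p>2\sqrt Af}$ and
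$$
n(f,t)=pm
$$
for an admissible~$t$, where~$m$ is a product of distinct primes ${\ell\equiv1\bmod3}$, none of which is bad or divides~$A$. Such a prime determines~$t$ up to sign. It does not divide~$A$, because ${0<|t|<p}$. Proposition~\ref{pgz} shows that
\begin{equation}
\label{egood}
\sum_{\sigma\in\Cl(Df^2)}\chi(\sigma)v_\gP(x^\sigma)\ne0
\end{equation}
whenever~$x$ has discriminant $Df^2$ and~$\gP$ lies above a prime good for~$f$.

Let~$N$ be a positive integer and~$\calF$ a non-empty set of integers ${f\sim N}$. Put
\begin{equation}
\label{etxy}
T=\sqrt AN,\qquad X=T^2,\qquad Y=T/|\calF|,\qquad Z=\exp\bigl((\log X)^{2/5}\bigr).
\end{equation}
Then ${\sqrt A\le Y\le T}$, and ${X/32\le n(f,t)\le X}$ for ${f\sim N}$ and ${|t|\le T/2}$.

\begin{proposition}
\label{psparse}
There are absolute constants ${\eps>0}$ and~$C_0$ with the following property. Assume that the order of~$\chi$ is odd or at least~$C_0$, that~$\calF$ consists of multiples of~$c$, and that
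\begin{equation}
\label{esparse}
Y\ge\exp\bigl((\log X)^{1/3}\bigr).
\end{equation}
Then some ${f\in\calF}$ has ${\gg T(\log X)^{-2}}$ good primes ${p\ge XY^{\eps-1}/32}$.
\end{proposition}

\begin{proposition}
\label{pdense}
Assume that ${A\le\exp\bigl(2(\log X)^{1/3}\bigr)}$. Then for all but $O(NZ^{-\kappa_1})$ integers ${f\sim N}$ there are ${\gg T(\log X)^{-2}}$ primes of the form $n(f,t)$, with~$t$ admissible and ${|t|\le T/2}$.
\end{proposition}

Both proofs depend on the distribution of~$n$ in residue classes, to which we turn first.

\subsection{The level of distribution}

Fix a non-zero smooth function~$\phi$ supported in ${[-1/2,1/2]}$, with ${0\le\phi\le1}$. Let $\varrho(d)$ be the number of roots of ${\nu^2\equiv A\bmod d}$; we have ${\varrho(d)\le\tau(d)}$ when~$d$ is prime to~$6$. Put ${g_f(d)=\varrho(d)/d}$ if ${\gcd(d,6f)=1}$, and ${g_f(d)=0}$ otherwise. Define $r_f(d)$ by
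$$
\calA_f(d)=\sum_{\substack{t\text{ admissible}\\ d\mid n(f,t)}}\phi(t/T)=g_f(d)\Xi_f+r_f(d),
$$
where~$\Xi_f$ is $T\hat\phi(0)$ times the density of the admissible integers. We also put
\begin{equation}
\label{epi}
\Pi_f=\Xi_f\prod_{\ell<X}(1-g_f(\ell))\gg T(\log X)^{-2}.
\end{equation}
The characters $(A/\cdot)$, $(-3/\cdot)$ and $(D/\cdot)$ are non-principal, and~$f$ has $O(\log X)$ prime factors. Hence~\eqref{epnt} gives, for ${i=1,2}$ and ${w_0\le u\le v}$,
\begin{equation}
\label{emert}
\sum_{\substack{u\le\ell<v\\ \ell\equiv i\bmod3}}g_f(\ell)=\frac12\log\frac{\log v}{\log u}+O(w_0^{-1/10}).
\end{equation}

If ${\gcd(d,6)>1}$, then ${r_f(d)=0}$. If~$d$ is prime to~$6$ and~$t$ is admissible, then ${d\mid n}$ exactly when ${t\equiv\nu f\bmod d}$ for a root~$\nu$ of ${\nu^2\equiv A}$, and this root is unique. Therefore
\begin{equation}
\label{emob}
\calA_f(d)=\sum_{\substack{b\mid f\\ \gcd(b,6)=1}}\mu(b)\sum_{\nu^2\equiv A\bmod d}\ \sum_{\substack{b\mid t\\ t\equiv\nu f\bmod d}}\phi(t/T),
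\end{equation}
where~$t$ is confined to the classes modulo~$96$ described above. Replacing each inner sum by the corresponding integral gives exactly $g_f(d)\Xi_f$. In particular,
\begin{equation}
\label{etriv}
r_f(d)\ll\tau(f)\tau(d).
\end{equation}
On average over~$\calF$, the moduli can be almost as large as ${T|\calF|=X/Y}$.

\begin{lemma}
\label{llevel}
For ${R\le X}$ and any complex numbers~$\beta_f$ with ${|\beta_f|\le1}$,
$$
\sum_{d\le R}\Bigl|\sum_{f\in\calF}\beta_fr_f(d)\Bigr|\ll Y^\eta(\log X)^{O(1)}(RX/Y)^{1/2}.
$$
\end{lemma}

\begin{proof}
Fix the classes of~$f$ and~$t$ modulo~$96$, and fix~$b$ in~\eqref{emob}. Write ${f=bf_1}$, ${t=bt_1}$ and ${d_1=d/\gcd(b,d)}$. The conditions become ${t_1\equiv\nu f_1\bmod d_1}$ and ${t_1\equiv t_0\bmod96}$, for some~$t_0$. Each pair $(d_1,\nu\bmod d_1)$ arises from at most $\tau(b)^2$ pairs $(d,\nu\bmod d)$. By Poisson summation, the error in the inner sum of~\eqref{emob} is
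$$
\frac T{96bd_1}\sum_{h\ne0}\hat\phi\Bigl(\frac{hT}{96bd_1}\Bigr)\,\ee\Bigl(\frac{ht_0\bar d_1}{96}\Bigr)\,\ee\Bigl(hf_1\frac{\overline{96}\,\nu}{d_1}\Bigr).
$$
Restrict to ${d_1\sim U}$ in one class modulo~$96$ and to ${\pm h\sim H}$, and put ${H_0=bU/T}$. Mellin inversion separates~$h$ from~$d_1$ in the smooth factor, at the cost ${O(H_0^{-1}(1+H/H_0)^{-3})}$.

We are left with a trigonometric polynomial evaluated at the $O(U\log X)$ points $\overline{96}\,\nu/d_1$. Its frequencies $hf_1$ are $O(HN/b)$, and the squares of the absolute values of its coefficients have sum
$$
\ll H\log(2H)S_b,\qquad S_b=\sum_{f\in\calF,\ b\mid f}\tau(f).
$$
By Lemma~\ref{lspace}, an arc of length $\sqrt A/U$ contains $O(A^{1/2+\eta})$ of the points. So the large sieve \cite[Theorem~7.7]{IK04} holds for them with the constant
$$
\ll A^{1/2+\eta}\bigl(HN/b+U/\sqrt A\bigr)=A^\eta U(1+H/H_0).
$$
Applying Cauchy's inequality and summing over dyadic~$H$ and~$U$, we find that the given~$b$ contributes
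$$
\ll A^\eta(\log X)^{O(1)}\tau(b)^2(RTS_b/b)^{1/2}.
$$
Finally, Cauchy's and H\"older's inequalities give
$$
\Bigl(\sum_b\tau(b)^2(S_b/b)^{1/2}\Bigr)^2\ll(\log X)^{O(1)}\sum_{f\in\calF}\tau(f)^2\ll(\log X)^{O(1)}|\calF|\,(N/|\calF|)^\eta.
$$
Since ${A\le Y^2}$ and ${N/|\calF|\le Y}$, the lemma follows.
\end{proof}

\section{Sparse sets of conductors}
\label{ssparse}

This section is devoted to Proposition~\ref{psparse}. The small constant~$\eps$ will be chosen at the end. We assume~$X$ large in terms of~$\eps$, and \textit{the implied constants do not depend on~$\eps$}. Put
$$
w=Y^{\eps^2},\qquad z=XY^{-1-\eps},\qquad\Pi=\sum_{f\in\calF}\Pi_f,
$$
and
\begin{gather*}
\calP_0=\{\ell\equiv2\bmod3:\ \ell<w_0\},\qquad\calP_1=\{\ell\equiv1\bmod3:\ \ell<w\},\\
\calP_2=\{\ell\equiv2\bmod3:\ w_0\le\ell<z\}.
\end{gather*}
By~\eqref{esparse} we have ${w>w_0}$. Let $\theta_0^\pm$ and $\theta_1^\pm$ be the standard sieves of level $Y^{\eps/8}$ for~$\calP_0$ and~$\calP_1$.

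Consider the pairs $(f,t)$ with ${f\in\calF}$, with~$t$ admissible and ${|t|\le T/2}$. We say that such a pair \textit{survives} if~$n$ has no prime factor in ${\calP_0\cup\calP_2}$. By~\eqref{eadm}, the number of prime factors ${\equiv2\bmod3}$ of~$n$, counted with multiplicity, is odd. Since ${z>X^{1/3}}$, a surviving pair has exactly one such factor. Thus
\begin{equation}
\label{eshape}
n=pm_1m,\qquad p\ge z,\qquad m\le Y^{1+\eps},
\end{equation}
where~$m_1$ is composed of primes of~$\calP_1$, and~$m$ of primes ${\ell\equiv1\bmod3}$ with ${\ell\ge w}$. A star on a sum over~$m$ will mean that~$m$ is of this form. By~\eqref{emert},
\begin{equation}
\label{esumm}
\sideset{}{^*}\sum_{m\le Y^2}g_f(m)\ll\eps^{-1}.
\end{equation}

We will show that
$$
\Sigma=\sum_{(f,t)\text{ survives}}\phi(t/T)\theta_1^+(n)
$$
is ${\gg\eps^{-1/2}\Pi}$, while the unwanted pairs contribute only $O(\Pi)$ to it.

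\subsection{The lower bound}

Let~$\theta_2$ be the sieve of Lemma~\ref{lhalf} for~$\calP_2$, of level $zY^{\eps/2}$, with coefficients~$\lambda_d$. The indicator of survival is at least
$$
\theta_0^-(n)\sum_{d\mid n,\ \lambda_d>0}\lambda_d+\theta_0^+(n)\sum_{d\mid n,\ \lambda_d<0}\lambda_d.
$$
Multiply this by ${\phi(t/T)\theta_1^+(n)\ge0}$ and sum. The moduli are at most $XY^{-1-\eps/4}$, and their coefficients are bounded by~$1$ and independent of~$f$. By Lemma~\ref{llevel}, \eqref{esparse} and~\eqref{epi}, the remainders contribute $o(\Pi)$.

In~\eqref{efl} for~$\theta_0^\pm$ we have ${s\ge\frac\eps8(\log X)^{1/12}}$, so the error there is smaller than any power of $1/\log X$. Consequently
$$
\Sigma\ge\sum_{f\in\calF}\Xi_fV(\calP_0,g_f)\,\theta_1^+[g_f]\,\theta_2[g_f]-o(\Pi).
$$
By Lemma~\ref{lhalf} and~\eqref{emert},
\begin{align*}
\theta_2[g_f]&\gg V(\calP_2,g_f)\Bigl(\frac{\eps\log Y}{\log X}\Bigr)^{1/2},\\
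\Xi_fV(\calP_0\cup\calP_1\cup\calP_2,g_f)&\gg\Pi_f\Bigl(\frac{\log X}{\log w}\Bigr)^{1/2}.
\end{align*}
Since ${\log w=\eps^2\log Y}$, we obtain
\begin{equation}
\label{elower}
\Sigma\gg\eps^{-1/2}\Pi.
\end{equation}

\subsection{Bad primes are rare}

\begin{lemma}
\label{lbad}
If the order of~$\chi$ is odd, or large enough in terms of~$\eps$, then the sum of $1/\ell$ over the bad primes in $[w,Y]$ is at most~$\eps^2$.
\end{lemma}

\begin{proof}
A character of odd order has no bad primes. In general put ${\Delta=Dc^2}$. Since ${|\calF|\le2N/c}$, we have ${|\Delta|\le2Y^2}$.

Let~$Q$ be a reduced primitive positive form of discriminant~$\Delta$, and let ${U\ge Y^6}$. The ellipse ${Q\le U}$ has area $2\pi U/\sqrt{|\Delta|}$ and perimeter $O(\sqrt U)$. The lattice points with ${\ell\nmid Q}$ have density ${(1-1/\ell)(1-(\Delta/\ell)/\ell)}$. A standard sieve of level~$w$ shows that the number of points in the ellipse for which~$Q$ has no prime factor below~$w$ is
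$$
\ll\frac U{\sqrt{|\Delta|}\log w}\prod_{\ell<w}\Bigl(1-\frac{(\Delta/\ell)}\ell\Bigr)+w^3\sqrt U\ll\frac U{|\Cl(\Delta)|\log w}.
$$
Here we used~\eqref{epnt} and the class number formula. The same bound therefore holds for the number of ideals in a given class whose norm is at most~$U$ and has no prime factor below~$w$.

Put ${j=2\lceil3/\eps^2\rceil}$. A product of~$j$ ideals~$\gl$ above bad primes in $[w,Y]$ lies in the kernel of~$\chi$ and has norm in $[Y^6,Y^j]$. Summing over dyadic~$U$ and over the classes in the kernel, we get
$$
\Bigl(\sum\frac1\ell\Bigr)^j\ll\frac{j!\,j\log Y}{\operatorname{ord}(\chi)\log w}=\frac{j!\,j}{\eps^2\operatorname{ord}(\chi)}.\qedhere
$$
\end{proof}

\subsection{Small cofactors}

Let $\Sigma_f(m)$ be the part of~$\Sigma$ with given~$f$ and with given~$m$ in~\eqref{eshape}. Let ${0<\gamma\le1/10}$. We majorize the indicator of these pairs, among those with ${m\mid n}$, by the standard upper sieve of level~$X^\gamma$ for the primes below~$X^\gamma$ that neither lie in~$\calP_1$ nor divide~$m$. Using~\eqref{efl}, \eqref{emert} and~\eqref{etriv}, we find that
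\begin{equation}
\label{eupper}
\Sigma_f(m)\ll\gamma^{-1}g_f(m)\Pi_f+X^{\gamma+o(1)}Y^{\eps/8}.
\end{equation}
For the terms with ${m_1>1}$ we have ${\theta_1^+\le\theta_1^+-\theta_1^-}$, and this difference is everywhere non-negative. So these terms satisfy~\eqref{eupper} with an additional factor $\exp(-1/(8\eps))$ in the first summand.

Take ${\gamma=\eps/8}$ and sum over ${m\le Y^{1-\eps}}$. Since ${Y\le T}$, the second summands add up to at most $T^{1-\eps/2}$, which is negligible. By~\eqref{esumm}, the terms with ${m_1>1}$ contribute
$$
\ll\eps^{-2}\exp(-1/(8\eps))\,\Pi\ll\Pi.
$$
Next, ${g_f(\ell m)\le g_f(\ell)g_f(m)}$. Hence, by Lemma~\ref{lbad}, the terms in which~$m$ is divisible by a bad prime, by a prime factor of~$A$, or by the square of a prime contribute
$$
\ll\eps^{-2}\bigl(\eps^2+w^{-1}\log X\bigr)\Pi\ll\Pi.
$$

\subsection{Large cofactors}

\begin{lemma}
\label{ltrans}
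For every ${f\in\calF}$, the sum of $\Sigma_f(m)$ over ${Y^{1-\eps}<m\le Y^{1+\eps}}$ is $O(\Pi_f)$.
\end{lemma}

\begin{proof}
The range is covered by $O(\eps\log Y)$ intervals ${[1.1U,1.9U]}$. It suffices to show that each of them contributes
\begin{equation}
\label{edyad}
\ll\frac{\Pi_f}{\eps\log Y}.
\end{equation}
If ${Y\le X^{1/3}}$, we use~\eqref{eupper} with ${\gamma=1/10}$. The second summands are again negligible. The usual bound for sums of non-negative multiplicative functions \cite[Theorem~01]{HT88}, together with~\eqref{esumm}, gives ${\sum^*_{m\sim U}g_f(m)\ll1/(\eps\log Y)}$. This proves~\eqref{edyad}.

Now let ${Y>X^{1/3}}$. Here~$m$ may exceed~$T$, and we have to make use of the summation over~$m$. Let~$\kappa$ be a sufficiently small absolute constant; we may assume that ${\eps<\kappa}$. Let $\theta_3^+,\theta_4^+$ be the standard upper sieves of level~$X^\kappa$ for
$$
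\calP_3=\{\ell\equiv2\bmod3:\ 5\le\ell<X^\kappa\},\qquad\calP_4=\{\ell\equiv1\bmod3:\ w\le\ell<X^\kappa\}.
$$
With a fixed weight ${\omega\ge0}$, the quantity to be estimated is at most
\begin{equation}
\label{etwo}
\sum_t\phi(t/T)\sum_{m\mid n}\omega(m/U)\,\theta_1^+(n)\,\theta_3^+(n)\,\theta_4^+(n/m),
\end{equation}
where~$t$ is now subject only to the condition that~$n$ be an integer prime to~$6$.

Expand the sieves. Let~$d$ be the modulus coming from $\theta_1^+\theta_3^+$ and~$d'$ that coming from~$\theta_4^+$. They are coprime, and ${dd'\le X^{3\kappa}}$. For~$m$ prime to~$6$, the sum over~$t$ is
$$
\sum_{k\mid6}\mu(k)\sum_{t^2\equiv Af^2\bmod q}\phi(t/T)=\sum_{k\mid6}\mu(k)\frac Tq\sum_{h\in\Z}\hat\phi\Bigl(\frac{hT}q\Bigr)W_h(Af^2;q),
$$
where ${q=\delta_fkd'\operatorname{lcm}(m,d)\ll X^{1/2+4\kappa}}$.

Consider first the terms with ${h\ne0}$. Those with ${|h|>X^{5\kappa}}$ are negligible, and so are those with ${q<TX^{-\kappa}}$. Fix $\gcd(m,d)$, so that~$q$ is proportional to~$m$, and remove the coprimality conditions on~$m$ by M\"obius inversion. The sums over~$m$ then take the form treated in Lemma~\ref{lweyl}. So these terms contribute ${O(X^{1/2-\kappa_0+O(\kappa)})}$ to~\eqref{etwo}, which is negligible for small~$\kappa$.

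Write ${\varrho_f(q)=W_0(Af^2;q)}$. Up to a bounded factor independent of $d,d'$, the terms with ${h=0}$ give
$$
T\sum_{\gcd(m,6)=1}\omega(m/U)\frac{\varrho_f(d'\operatorname{lcm}(m,d))}{d'\operatorname{lcm}(m,d)}.
$$
For ${\ell\ge5}$ we have ${\varrho_f(\ell^j)\le2\ell^{\lfloor j/2\rfloor}}$, and ${\varrho_f(\ell^j)=1+(A/\ell)}$ if ${j\ge1}$ and ${\ell\nmid Af}$. Hence the Dirichlet series of this sum is ${\zeta(1+s)L(1+s,(A/\cdot))}$ times an Euler product which is holomorphic and at most $X^{o(1)}$ in absolute value for ${\Re s\ge-1/20}$. By~\eqref{elind}, moving the contour to this line leaves an error $X^{o(1)}U^{-1/20}$, negligible even after summation over $d,d'$. The residue at ${s=0}$ is a constant multiple of
$$
g(d)g'(d')\prod_{\ell\ge5}(1-1/\ell)s_\ell,\qquad s_\ell=\sum_{j\ge0}\frac{\varrho_f(\ell^j)}{\ell^j}\le1+\frac4{\ell-1},
$$
where $g,g'$ are multiplicative and
$$
1-g(\ell)=\frac{1-\varrho_f(\ell)/\ell}{s_\ell},\qquad1-g'(\ell)=\frac1{s_\ell}.
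$$
Now apply~\eqref{efl} to the three sieves. The factors~$s_\ell$ with ${\ell<X^\kappa}$ cancel, and the product over ${\ell\ge X^\kappa}$ is bounded by~\eqref{epnt}. Therefore~\eqref{etwo} is
$$
\ll\frac T{\log X}\prod_{\ell\in\calP_1\cup\calP_3}\Bigl(1-\frac{\varrho_f(\ell)}\ell\Bigr)\ll\frac{\Pi_f}{\log X}\Bigl(\frac{\log X}{\log w}\Bigr)^{1/2}.
$$
In the last step we used~\eqref{emert} and the relation ${\Pi_f\asymp T\prod_{5\le\ell<X}(1-\varrho_f(\ell)/\ell)}$. This proves~\eqref{edyad}.
\end{proof}

\subsection{Completing the proof}

Fix~$\eps$ so small that the lower bound~\eqref{elower} exceeds by at least~$\Pi$ the contributions estimated in the last two subsections. Then choose~$C_0$ according to Lemma~\ref{lbad}.

The remaining pairs have ${m_1=1}$, so that each contributes at most~$1$ to~$\Sigma$. Their number is thus at least ${\Pi\gg|\calF|T(\log X)^{-2}}$. For each of them~$m$ is square-free, prime to~$A$, free of bad primes and at most $Y^{1-\eps}$. Hence
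$$
p\ge XY^{\eps-1}/32\ge TY^\eps/32>2\sqrt Af,
$$
and~$p$ is good for~$f$. Proposition~\ref{psparse} is proved.

\section{Dense sets of conductors}
\label{sdense}

We now prove Proposition~\ref{pdense}, following the plan of~\cite{FI97}. Throughout this section both~$A$ and $\log X$ are $Z^{o(1)}$, and~$t$ is admissible until we say otherwise. Put
$$
H_f=\prod_\ell(1-g_f(\ell))(1-1/\ell)^{-1}.
$$
By~\eqref{emert} and~\eqref{epi} we have ${H_f\Xi_f\gg T/\log X}$. We will show that, whenever ${|\beta_f|\le1}$,
\begin{equation}
\label{efi}
\sum_{f\sim N}\beta_f\Bigl(\sum_t\phi(t/T)\Lambda(n)-H_f\Xi_f\Bigr)\ll XZ^{-3\kappa_1}.
\end{equation}
Since ${n\equiv2\bmod3}$ is not a square, proper prime powers contribute at most $X^{1/3+o(1)}$ for each~$f$. So the proposition follows from~\eqref{efi} on choosing the signs~$\beta_f$ suitably. We put ${\beta_f=0}$ outside $[N,2N)$.

For our integers~$n$ we have
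\begin{equation}
\label{evau}
\Lambda(n)=\sum_{d\mid n}\mu(d)\alpha(n/d),\qquad\alpha(m)=\log m-\sum_{k\mid m,\ k\le X^{4/5}}\Lambda(k).
\end{equation}
Here ${0\le\alpha(m)\le\log m}$, and ${\alpha(m)=0}$ for ${m\le X^{4/5}}$. Thus only the terms with ${d\le X^{1/5}}$ occur.

\subsection{The main term}

Consider the terms with ${d\le X^{1/10}}$. The argument that gave~\eqref{etriv} also gives
$$
\sum_{t:\ d\mid n}\phi(t/T)\log n=g_f(d)\Xi'_f+O(X^\eta)
$$
with some ${\Xi'_f\ll T\log X}$. To the moduli ${dk\le X^{9/10}}$ we apply Lemma~\ref{llevel}, with~$\calF$ the set of all ${f\sim N}$. Up to an error $O(X^{19/20+\eta})$ in~\eqref{efi}, these terms give, for each~$f$,
$$
\sum_{d\le X^{1/10}}\mu(d)\Bigl(\Xi'_fg_f(d)-\Xi_fg_f(d)\log d-\Xi_f\sum_{k\le X^{4/5}}\Lambda(k)g_f(dk)\Bigr).
$$
If~$k$ is~$1$ or a prime power, then
$$
\sum_d\frac{\mu(d)g_f(dk)}{d^s}=\frac{G_k(s)}{\zeta(1+s)L(1+s,(A/\cdot))},
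$$
where~$G_k$ is holomorphic and $O(X^\eta/k)$ for ${\Re s\ge-1/20}$. This function vanishes at ${s=0}$, and for ${k=1}$ its derivative there is~$H_f$. By Perron's formula and~\eqref{elind}, our expression equals ${H_f\Xi_f+O(TX^{-\kappa_2})}$.

\subsection{The M\"obius function on a quadratic form}

\begin{lemma}
\label{lsw}
Let ${Q=ax^2+2bxy+a'y^2}$ be a reduced form with ${b^2-aa'=A}$. Let ${X^{1/30}\le\rho\le X}$ and ${k\le Z^2}$. The sum of $\mu(Q(\bfr))$ over the non-zero ${\bfr\in\Z^2}$ lying in a given class modulo~$k$ and in a given square contained in $[0,4\rho]^2$ is $O(\rho^2Z^{-30})$.
\end{lemma}

\begin{proof}
With an acceptable error, we replace the square by a smooth function of $\bfr/\rho$ which vanishes for ${|\bfr|\le\rho Z^{-30}}$ and has $j$-th derivatives $O_j(Z^{30j})$. Let ${F=\Q(\sqrt A)}$. To ${\bfr=(r,s)}$ attach the totally positive number ${\xi=ar+(b+\sqrt A)s}$, of norm $aQ(\bfr)$. Both its conjugates lie within a factor $A^{O(1)}$ of~$|\bfr|$. The class of~$\bfr$ corresponds to a union of classes of~$\calO_F$ modulo $6ak$, and we fix one of them.

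Then ${\mathfrak g=(\xi,6ak)}$ is fixed, and ${(\xi)=\mathfrak g\mathfrak b}$ with~$\mathfrak b$ prime to ${\mathfrak q=6ak\mathfrak g^{-1}}$. We detect the conditions on~$\xi$ by the Hecke characters~$\psi$ of~$F$ modulo~$\mathfrak q$ and the two infinite places. These are the characters of a compact one-dimensional group, whose volume is $Z^{O(1)}$ by the class number formula. Truncating the Fourier expansion, with a negligible error, we obtain $Z^{O(1)}$ sums
\begin{equation}
\label{ehecke}
\sum_{\mathfrak b}\mu\bigl(\mathrm N(\mathfrak g\mathfrak b)/a\bigr)\psi(\mathfrak b)\,\omega_\psi(\mathrm N\mathfrak b/\rho^2),
\end{equation}
where~$\mu$ is taken to vanish on non-integers. Here~$\psi$ has analytic conductor $Z^{O(1)}$, and~$\omega_\psi$ is supported in $[Z^{-O(1)},Z^{O(1)}]$, with $j$-th derivatives $O_j(Z^{O(j+1)})$.

The Dirichlet series of~\eqref{ehecke} is $L(s,\psi)^{-1}$ times an Euler product. For ${\Re s\ge3/4}$ the factors of this product are ${1+O(\ell^{-3/2})}$ if ${\ell\nmid6ak}$, and $O(1)$ otherwise.

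The classical zero-free region \cite[Theorem~5.10]{IK04} holds for $L(s,\psi)$ with no exceptional zero. Indeed, such a zero would belong to the zeta function of a field~$F'$ of degree~$2$ or~$4$. By \cite[Lemma~8]{St74}, a real zero of~$\zeta_{F'}$ exceeding ${1-1/(96\log|\operatorname{disc}F'|)}$ is a zero of the zeta function of a quadratic field, and Theorem~\ref{thqrh} rules this out. Moving the contour into the zero-free region, up to height $\exp(\sqrt{\log X})$, we bound~\eqref{ehecke} by ${\rho^2Z^{O(1)}\exp(-\kappa_3\sqrt{\log X})}$. This proves the lemma.
\end{proof}

\subsection{The bilinear sum}

It remains to estimate the contribution to~\eqref{efi} of the terms of~\eqref{evau} with ${X^{1/10}<d\le X^{1/5}}$. As in~\eqref{emob}, we replace ${d\mid n}$ by ${t\equiv\nu f\bmod d}$, and we remove the coprimality of~$t$ and~$f$ by summing $\mu(k)$ over their common divisors~$k$ prime to~$6$. Let ${\gamma>0}$ be a small constant. The terms with ${k>Z^\gamma}$ contribute
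\begin{equation}
\label{etail}
\ll\log X\sum_{Z^\gamma<k<2N}\ \sum_{d\le X^{1/5}}\tau(d)\frac Nk\Bigl(\frac{T\gcd(d,k)}{dk}+1\Bigr)\ll XZ^{-\gamma/2}.
\end{equation}

Fix ${k\le Z^\gamma}$ and use~\eqref{epar} with ${B=A}$. Put ${\bfr=(r,s)}$. To the pair ${(t,f)=(dx+\nu y,y)}$ attach the vector ${\bfx=(rx+uy,sx+vy)\in\Z^2}$. Then
$$
d=Q(\bfr),\qquad f=\det(\bfr,\bfx),\qquad t=\langle\bfr,\bfx\rangle,\qquad t^2-Af^2=Q(\bfr)Q(\bfx),
$$
where $\langle\cdot,\cdot\rangle$ is the bilinear form of~$Q$. We fix~$Q$, a range ${|\bfr|\sim\rho}$, and the classes of~$\bfr$ and~$\bfx$ modulo $96k$. This decides all the congruence conditions and the value of~$\delta_f$, so that $\alpha(n/d)$ becomes a function of~$\bfx$ alone. Taking all~$k$ together, there are at most $Z^{5\gamma+o(1)}$ such pieces. In each of them
$$
X^{1/30}\le\rho\le X^{1/10},\qquad|\bfx|\le Z^{o(1)}N/\rho.
$$

Put ${\mu_\bfr=\mu(Q(\bfr))}$ for the vectors~$\bfr$ of a given piece, and ${\mu_\bfr=0}$ for all others. Note that $\mu(Q(\bfr))$ vanishes anyway when~$\bfr$ is not primitive. By Cauchy's inequality, the square of the piece is at most $Z^{o(1)}(N/\rho)^2S$ in absolute value, where
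$$
S=\sum_{\bfx\in\Z^2}\Bigl|\sum_\bfr\mu_\bfr\,\beta_{\det(\bfr,\bfx)}\,\phi\bigl(\langle\bfr,\bfx\rangle/T\bigr)\Bigr|^2.
$$
We claim that
\begin{equation}
\label{es}
S\ll N^2\rho^2Z^{-\kappa_4},
\end{equation}
with~$\kappa_4$ independent of~$\gamma$. Together with~\eqref{etail}, this implies~\eqref{efi} on taking ${\gamma=\kappa_4/20}$.

To prove~\eqref{es}, expand the square as a sum over $\bfr,\bfr'$, and put ${q=\det(\bfr,\bfr')}$. Each value of~$q$ comes from $O(\rho^2)$ pairs of primitive vectors. Let ${1\le E\le Z}$. The pairs with ${|q|\le2\rho^2/E}$ contribute at most $N^2\rho^2Z^{o(1)}/E$. At this cost we insert a smooth function of $Eq/\rho^2$ vanishing for ${|q|\le\rho^2/E}$.

For the other pairs we take ${f=\det(\bfr,\bfx)}$ and ${f'=\det(\bfr',\bfx)}$ as new variables, so that ${\bfx=(f\bfr'-f'\bfr)/q}$. We have ${\bfr'\equiv\lambda\bfr\bmod q}$ with a unit~$\lambda$, and~$\bfx$ is integral exactly when ${f'\equiv\lambda f\bmod q}$. The indicator of this congruence is
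$$
\frac1{|q|}\sum_{j\mid q}\ \sum_{h\in(\Z/j\Z)^\times}\ee\Bigl(\frac{h(\lambda f-f')}j\Bigr).
$$
The product of the cut-off, of $\rho^2/|q|$ and of the two values of~$\phi$ is a smooth function of the bounded variables $f/N$, $f'/N$, $\bfr/\rho$, $\bfr'/\rho$. Its derivatives of any fixed order are at most $(AE)^{O(1)}$. By Fourier inversion it is an integral of linear phases with frequency ${\xi\in\mathbb R^6}$, against a measure for which ${1+|\xi|}$ has integral at most $(AE)^{O(1)}$ in absolute value. For fixed~$\xi$ we must therefore estimate
\begin{equation}
\label{esep}
\rho^{-2}\sum_{\bfr,\bfr':\ q\ne0}\mu'_\bfr\mu''_{\bfr'}\sum_{j\mid q}\ \sum_{h\in(\Z/j\Z)^\times}P_1(h\lambda/j)P_2(-h/j).
\end{equation}
Here $\mu'_\bfr$ and $\mu''_\bfr$ are~$\mu_\bfr$ times linear phases, and $P_1,P_2$ are trigonometric polynomials of length~$N$ with coefficients bounded by~$1$.

Consider first ${j>Z}$. We have ${j\le4\rho^2}$, and $O(\rho^4/j)$ pairs satisfy ${j\mid q\ne0}$. Multiplication by~$\lambda$ permutes the classes~$h$. Since ${\rho^4\le N}$, the large sieve bounds this part of~\eqref{esep} by a constant times
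$$
\frac{\rho^2}Z\sum_{j\le4\rho^2}\ \sum_{h\in(\Z/j\Z)^\times}\bigl(|P_1(h/j)|^2+|P_2(h/j)|^2\bigr)\ll\frac{N^2\rho^2}Z.
$$

For ${j\le Z}$, fix~$\bfr'$, and then fix $j$, $h$ and the class of~$\bfr$ modulo~$j$, in at most~$Z^4$ ways. This decides whether ${j\mid q}$ and determines $\lambda\bmod j$. The condition ${q\ne0}$ removes only the vector ${\bfr=\bfr'}$. The vectors~$\bfr$ run through one class to a modulus at most~$Z^2$, in a region whose boundary has length $O(\rho)$. Tiling this region by squares of side $\rho Z^{-10}$ and using Lemma~\ref{lsw}, we find that ${\sum\mu'_\bfr\ll(1+|\xi|)\rho^2Z^{-10}}$. So this part of~\eqref{esep} is ${O((1+|\xi|)N^2\rho^2Z^{-6})}$.

Altogether
$$
S\le N^2\rho^2Z^{o(1)}\bigl(E^{-1}+E^{O(1)}Z^{-1}\bigr).
$$
Taking for~$E$ a small power of~$Z$, we obtain~\eqref{es}. Proposition~\ref{pdense} is proved.

\section{Proof of Theorem~\ref{thind}}
\label{sind}

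Write ${\Delta=Dc^2}$, and let~$\calS$ be a finite non-empty set of positive multiples of~$c$. We will find ${f\in\calS}$ and a prime~$p$, good for~$f$, such that no place above~$p$ divides a singular modulus of discriminant $Df'^2$ with ${f'\in\calS\smallsetminus\{f\}}$. In view of~\eqref{egood}, there is then no linear relation whose non-zero coefficients correspond exactly to the elements of~$\calS$. This will prove the theorem.

\subsection{Preparations}

For a finite set~$\mathcal T$ of positive integers put ${\|\mathcal T\|=\sqrt A\sum_{f\in\mathcal T}f}$, and let ${\calL=\log\|\calS\|}$. Since ${\|\calS\|\ge c\sqrt A\ge\sqrt C}$, we may assume that~$\calL$ and $c\sqrt A$ are large.

Let~$\calS^*$ consist of the elements of~$\calS$ that divide no other element of~$\calS$. Let~$p$ be good for some ${f\in\calS^*}$, and let~$t$ be the corresponding admissible integer. Suppose that a place above~$p$ divides a singular modulus of discriminant $Df'^2$, where ${f'\in\calS\smallsetminus\{f\}}$ and ${p>f'}$. By Proposition~\ref{pgz} there is~$t'$ with ${|t'|<\sqrt Af'}$ and ${4p\mid Af'^2-t'^2}$. Changing its sign if necessary, we have ${p\mid tf'-t'f}$. We claim that
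\begin{equation}
\label{eclash}
p\mid tf'-t'f\ne0.
\end{equation}
Indeed, otherwise ${(f',t')=\lambda(f,t)}$ with a rational~$\lambda$. Its denominator divides $\gcd(f,t)$, which is a power of~$2$. If~$f$ is even, then ${\delta_f=4}$, so that $\lambda^2n(f,t)$ is an integer, while $n(f,t)$ is odd. Hence~$\lambda$ is an integer in every case, contradicting ${f\in\calS^*}$.

The sum of the divisors of any ${f\in\calS}$ is at most $f\calL$. Therefore ${\|\calS^*\|\ge\|\calS\|/\calL}$. Split~$\calS^*$ into at most~$2\calL$ non-empty \textit{blocks} ${\calF=\calS^*\cap[N,2N)}$, with~$N$ a power of~$2$. In the notation~\eqref{etxy} we have ${\|\calF\|\asymp X/Y}$. Some block satisfies
\begin{equation}
\label{eheavy}
\|\calF\|\ge\|\calS\|/(2\calL^2).
\end{equation}
Call a block \textit{heavy} if ${\|\calF\|\ge\|\calS\|\calL^{-10}}$. For such a block ${T\le\|\calS\|\ll X\calL^{10}}$, and so ${\log X\asymp\calL}$.

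\subsection{Some heavy block is sparse}

Assume that a heavy block satisfies~\eqref{esparse}. By Proposition~\ref{psparse}, one of its elements~$f$ has ${\gg T\calL^{-2}}$ good primes
$$
p\ge P=XY^{\eps-1}/32\gg Y^\eps\calL^{-10}\|\calS\|.
$$
These primes exceed all the elements of~$\calS$. We apply Proposition~\ref{pcommon} with ${\eta=\eps/4}$, and recall that ${A\le Y^2}$. The number of these primes satisfying~\eqref{eclash} for some ${f'\in\calS}$ is
$$
\ll A^\eta T\|\calS\|/P\ll TY^{-\eps/2}\calL^{10}.
$$
By~\eqref{esparse} this is $o(T\calL^{-2})$, so a prime with the required property remains.

\subsection{All heavy blocks are dense}

Now assume that no heavy block satisfies~\eqref{esparse}. Let~$\calF$ be the heavy block with the largest~$N$. Every block up to~$\calF$ has ${\|\cdot\|\le2X/\sqrt A}$, so~\eqref{eheavy} gives ${\|\calS\|\ll\calL^2X/\sqrt A}$. The later blocks are not heavy, and their union has ${\|\cdot\|\ll\calL^{-7}X/\sqrt A}$.

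We have ${A\le Y^2}$ and ${|\calF|\ge N/Y}$, with ${Y<\exp((\log X)^{1/3})}$. Hence Proposition~\ref{pdense} applies, and~$\calF$ is not contained in its exceptional set. Let~$f$ be the largest element of~$\calF$ that is not exceptional. It has ${\gg T\calL^{-2}}$ good primes ${p\ge X/32}$.

Let~$\calS'$ be the set of elements of~$\calS$ exceeding~$f$. Each of them divides either an exceptional element of~$\calF$ or an element of a later block. Thus
$$
\|\calS'\|\ll\calL^{-6}X/\sqrt A.
$$
In particular, our primes exceed all the elements of~$\calS$. By Proposition~\ref{pcommon} with ${\eta=1/2}$, only $O(T\calL^{-6})$ of them satisfy~\eqref{eclash} with some ${f'\in\calS'}$.

Finally, \eqref{eclash} is impossible for ${f'<f}$. Indeed, ${tf'-t'f}$ would be a non-zero multiple of $cp$, whereas
$$
|tf'-t'f|<2\sqrt Af^2\le8X/\sqrt A<cX/32\le cp.
$$
Again a prime with the required property remains. Theorem~\ref{thind} is proved.

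\section{Proof of Theorem~\ref{thmain}}
\label{smain}

Let~$\mathcal V$ be the complex vector space with a basis $[x]$ indexed by the non-zero singular moduli. The group $\Gal(\bar\Q/\Q)$ acts on it, and $\dv$ extends to an equivariant linear map on~$\mathcal V$. A product $x_1^{m_1}\cdots x_k^{m_k}$ has the \textit{exponent vector} ${\bfm=\sum m_i[x_i]}$.

Let~$K$ be an imaginary quadratic field of discriminant~$D$. A \textit{ring class character} of~$K$ is a character~$\chi$ of $\Gal(\bar\Q/K)$ factoring through some $\Cl(Df^2)$. The integers~$f$ with this property are the multiples of one integer~$c$, the conductor of~$\chi$. We denote by~$\pi_\chi$ the projector onto the $\chi$-eigenspace of $\Gal(\bar\Q/K)$.

\subsection{Separating the characters}

\begin{lemma}
\label{lsep}
If ${\chi^2\ne1}$, then $\pi_\chi\mathcal V$ has the basis
$$
\mathbf e_n=\sum_{\sigma\in\Cl(Dc^2n^2)}\bar\chi(\sigma)[x_n^\sigma]\qquad(n\ge1),
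$$
where~$x_n$ is any singular modulus of discriminant $Dc^2n^2$.
\end{lemma}

\begin{proof}
The singular moduli of discriminant $Df^2$ span the regular representation of $\Cl(Df^2)$. So we need only show that~$\chi$ does not occur in the span of the singular moduli with another CM field~$K'$.

Ring class fields are generalized dihedral over~$\Q$, see \cite[Lemma~9.3]{Co13}. Hence every two-dimensional irreducible constituent of that span has as its determinant the quadratic character of~$K'$. On the other hand, the representation induced by~$\chi$ is irreducible of dimension~$2$, and its determinant is the quadratic character of~$K$. The claim follows by Frobenius reciprocity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Let~$M_0$ be an integer exceeding~$2$, the constant~$C$ of Theorem~\ref{thind}, and the class numbers of all the discriminants with ${|\Delta|<C}$. Put ${M=M_0!}$.

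Let~$\bfm$ be the exponent vector of our product. By assumption, $\dv\bfm$ is Galois invariant. Let ${K\ne\Q(\sqrt{-3})}$, and let~$\chi$ be a ring class character of~$K$ with ${\chi^M\ne1}$. Then
$$
\dv(\pi_\chi\bfm)=\pi_\chi(\dv\bfm)=0.
$$
The order of~$\chi$ exceeds~$M_0$, and therefore ${|D|c^2\ge C}$. By Theorem~\ref{thind}, applied to~$\bar\chi$, and Lemma~\ref{lsep}, the map $\dv$ is injective on $\pi_\chi\mathcal V$. Hence ${\pi_\chi\bfm=0}$.

Thus the part of~$\bfm$ with CM field~$K$ involves only characters with ${\chi^M=1}$, and it is fixed by~$\sigma^M$ for every ${\sigma\in\Gal(\bar\Q/K)}$. Any other~$\sigma$ acts as an involution on the ring class fields of~$K$, and~$M$ is even. The theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cprim}]
The vector ${\mathbf v=\bfm^{\sigma^M}-\bfm}$ is the exponent vector of a product equal to~$1$. By Theorem~\ref{thmain} it is fixed by~$\sigma^M$. Hence ${\bfm^{\sigma^{Mj}}=\bfm+j\mathbf v}$ for all ${j\ge1}$. The orbit of~$\bfm$ is finite, so ${\mathbf v=0}$.
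\end{proof}

\subsection{The two types of examples}
\label{ssex}

Consider the natural map ${\mathcal V\to\bar\Q^\times\otimes\C}$. On the span of any set of singular moduli, its kernel is spanned by exponent vectors of products equal to~$1$.

\paragraph{Genus type}
Let~$N$ be large. There are ${\gg N}$ fundamental discriminants~$D$ divisible by~$5$ with ${-D\sim N}$. For each of them the Hilbert class field of ${K=\Q(\sqrt D)}$ contains~$\sqrt5$. Let~$\chi_D$ be the character of $K(\sqrt5)/K$, and let~$x_D$ be a real singular modulus of discriminant~$D$. The number
$$
u_D=\prod_{\sigma\in\Cl(D)}(x_D^\sigma)^{\chi_D(\sigma)}
$$
lies in $K(\sqrt5)$ and is real, so it lies in $\Q(\sqrt5)$. By Proposition~\ref{pgz} it is a unit outside the primes ${p\le6N}$. The group of such elements of $\Q(\sqrt5)$ has rank $O(N/\log N)$. Hence the~$u_D$ are multiplicatively dependent, which gives the required relation.

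\paragraph{Eisenstein type}
Given~$M$, pick a ring class character~$\chi$ of $\Q(\sqrt{-3})$ with ${\chi^{2M}\ne1}$, and let~$c$ be its conductor. Since ${9f^2-t^2=(3f-t)(3f+t)}$, Proposition~\ref{pgz} shows that a non-zero singular modulus of discriminant $-3f^2$ is a unit outside the primes ${p\le6f}$.

The images of ${\mathbf e_1,\ldots,\mathbf e_N}$ in ${\bar\Q^\times\otimes\C}$ are linear combinations of norms to the ring class field of conductor~$c$. These norms are units outside the primes ${p\le6cN}$, so they span a space of dimension $O_c(N/\log N)$. For large~$N$ the kernel of our map therefore contains a non-zero vector of $\pi_\chi\mathcal V$. Consequently some product of singular moduli with CM field $\Q(\sqrt{-3})$ equals~$1$ and has an exponent vector with ${\pi_\chi\bfm\ne0}$. This vector is not invariant under all~$\sigma^M$.

\end{document}
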